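\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\St}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mx}{\mathfrak{m}}
\newcommand{\ot}{\otimes}
\newcommand{\gm}{\gamma}
\newcommand{\Kt}{\widetilde{K}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

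\begin{document}
\title{Cardinalities in the Telescopic Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We find the minimal polynomial of the cardinality of $BC_p$ in the
 rationalised $T(h)$-local sphere. For $h\ge 3$ it has roots that are
 invisible to Morava $E$-theory, and we explain these in terms of
 nilmanifolds.
\end{abstract}
\maketitle

\section{Introduction}\label{sec-intro}

Let $p$ be a prime and $h$ a positive integer, and write
$S_h=L_{T(h)}S$ for the telescopic sphere of height $h$. Our subject
is the cardinality
\[ |A|_h\in\pi_0S_h \]
of a $\pi$-finite space $A$. This is the composite
$S_h\to S_h^A\simeq L_{T(h)}\Sigma^\infty A_+\to S_h$, in which the
middle map is the inverse of the norm. The norm was shown to be
invertible by Kuhn~\cite{ku:tate} when $A=BG$, and by Carmeli, Schlank
and Yanovski~\cite{csy:amb} in general, following the $K(h)$-local
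work of Hopkins and Lurie~\cite{hl:amb}.

The image of $|A|_h$ in Morava $E$-theory is known. If $A$ is a
$p$-space, it is the homotopy cardinality of the space of maps from
the torus $T^h$ to $A$; see~\cite{lu:ell} and~\cite{bcsy:card}. In
particular $|BC_p|_h$ maps to $p^{h-1}$. The kernel of
$\pi_0L_{K(h)}S\to\pi_0E_h$ is the
nilradical~\cite[Proposition 2.2.6]{csy:ht}, so this determines
$K(h)$-local cardinalities modulo nilpotents. At height one, Carmeli
and Yuan~\cite{cy:gw} have calculated them exactly.

For $h\ge 2$ the telescope conjecture is false~\cite{bhls:tel}, and
much less is known about cardinalities in $S_h$, as is pointed out
in~\cite{bcsy:card}. To our knowledge it has been open whether
$|BC_p|_h$ equals $p^{h-1}$ modulo nilpotents. We will see that this
is true for $h=2$ and false for all $h\ge 3$.

\subsection{Notation and conventions}

Spectra are $p$-local, and we write $\ot$ for the smash product. We
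identify an ordinary ring with its Eilenberg--MacLane spectrum. A
spectrum $Z$ is \emph{$d$-truncated} if $\pi_qZ=0$ for $q>d$. For a
finite spectrum $V$ we put $\End(V)=V\ot DV$. We write $L_r^f$ for
localisation with respect to $T(0)\vee\dots\vee T(r)$, where
$T(0)=\Q$. Homology has coefficients in $\Fp$ unless others are
shown.

A \emph{$p$-space} is a $\pi$-finite space whose homotopy groups are
$p$-groups. For any $\pi$-finite space $Z$ we write
$|Z|=\sum_{z\in\pi_0Z}\prod_{i>0}|\pi_i(Z,z)|^{(-1)^i}$ for its
homotopy cardinality. We have $|A\times A'|_h=|A|_h|A'|_h$, so the
cardinalities of $p$-spaces span a subring $R_h\subseteq\pi_0S_h$.

Given $g\in GL_n(\Z)$, we write $M_g$ for the mapping torus of
$g\colon T^n\to T^n$. If $g$ is unipotent, this is a nilmanifold of
dimension $n+1$.

\subsection{Statement of results}

We collect our conclusions in a single theorem.

\begin{theorem}\label{thm-main}
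 Let $p$ be any prime, and let $h\ge 2$.
 \begin{itemize}
 \item[(a)] The minimal polynomial over $\Q$ of
  $|BC_p|_h\in\Q\ot\pi_0S_h$ is
  \[ (t-p)(t-p^2)\cdots(t-p^{h-1}). \]
 \item[(b)] For each unipotent matrix $g\in GL_{h-1}(\Z)$ there is a
  ring homomorphism $R_h\to\Z$ such that
  \[ |A|_h\longmapsto|\Map(M_g,A)| \]
  for all $p$-spaces $A$.
 \item[(c)] If $h\ge 3$ then the kernel of
  $\pi_0S_h\to\pi_0L_{K(h)}S$ contains elements that are not
  nilpotent, and $\Q\ot\pi_0S_h$ has infinitely many idempotents.
 \end{itemize}
\end{theorem}

The case $g=1$ of~(b) is the homomorphism given by $E$-theory.
Part~(c) should be compared with the theorem of Barthel, Schlank,
Stapleton and Weinstein~\cite{bssw:rat}, which gives
$\Q\ot\pi_0L_{K(h)}S=\Q_p$. We do not determine all the homomorphisms
$R_h\to\Z$.

Here is a sketch of the argument. In Section~\ref{sec-rel} we show
that $|BC_p|_h$ satisfies the polynomial in~(a). This is an easy
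consequence of known results on the Balmer spectrum of an Abelian
group. The real work is to show that there are not too many other
relations, which is the content of~(b).

For this we put $n=h-1$, and let $e$ be the connective cover of Morava
$E$-theory of height $n$. In Section~\ref{sec-fg} we find an element
$\gm$ of the stabiliser group which fixes a deformation in
characteristic zero. It acts on the Lie algebra of that deformation
almost trivially, but on its torsion points almost as $g$ does. The
deformations in question are of the kind studied by
Lubin~\cite{lu:fin} and Gross~\cite{gr:can}.

In Section~\ref{sec-thh} we study the Hochschild homology of $e$
twisted by $\gm$, and show that a given power of the periodicity
element of $e$ has large additive order there. In
Sections~\ref{sec-segal} and~\ref{sec-tr} we prove a boundedness
theorem for twisted $\TR$, with a bound that does not depend on $\gm$.
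We follow the method of Hahn and Wilson~\cite{hw:red}, which combines
the Segal conjecture with vanishing of the canonical map. The idea of
twisting by an automorphism close to the identity, and of using
boundedness to obtain $T(h)$-local information, is due to Burklund,
Hahn, Levy and Schlank~\cite{bhls:tel}.

In Section~\ref{sec-sqz} we use a theorem of Kuhn~\cite{ku:loc} and
the purity theorem~\cite{lmmt:pur,cmnn:desc} to show that the relative
$K$-theory of a twisted square-zero extension of $e$ is concentrated
at height $h$. By a theorem of Ben-Moshe, Carmeli, Schlank and
Yanovski~\cite{bcsy:card}, the element $|A|_h$ acts on this spectrum
through the class of the module $E^A$. On the bottom homotopy group,
that class acts as the Lefschetz number of $\gm$ on $E^*A$. We put
these facts together in Section~\ref{sec-lef}.

\section{Relations between cardinalities}\label{sec-rel}

We start with the upper bound.

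\begin{proposition}\label{prop-upper}
 Suppose that $h\ge 2$, and put $c=|BC_p|_h$. Then
 $\prod_{i=1}^{h-1}(c-p^i)=0$ in $\Q\ot\pi_0S_h$. Moreover, each of
 the elements $|BC_{p^m}|_h$ is algebraic over $\Q$.
\end{proposition}

The proof follows Lemma~\ref{lem-eps}.

\begin{definition}
 For a finite $p$-group $H$ we put
 \[ \epsilon(H)=\sum_{H'\le H}\mu(H',H)\,|H'|\,|BH'|_h
    \in\Q\ot\pi_0S_h, \]
 where $\mu$ is the M\"obius function of the lattice of subgroups.
 Thus $|G|\,|BG|_h=\sum_{H\le G}\epsilon(H)$.
\end{definition}

\begin{lemma}\label{lem-eps}
 If $H$ cannot be generated by $h$ elements, then $\epsilon(H)=0$.
\end{lemma}
\begin{proof}
 Let $\iota_H$ be the idempotent in the rational Burnside ring whose
 mark is one at $H$ and zero at all proper subgroups. By Gluck's
 formula~\cite{gl:idem} we have
 $|H|\iota_H=\sum_{H'}\mu(H',H)|H'|[H/H']$. The Burnside ring maps to
 $\pi_0S_h^{BH}$, and integration over $BH$ sends $[H/H']$ to
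 $|BH'|_h$. It therefore suffices to show that $\iota_H$ maps to zero
 in $\Q\ot\pi_0S_h^{BH}$. There is a surjection $H\to U=C_p^{h+1}$,
 and $\iota_H$ is a multiple of the inflation of $\iota_U$, so we may
 assume that $H=U$.

 By~\cite[Theorem 1.3]{bhnnns:bal} there is a finite $U$-spectrum $Y$
 whose underlying spectrum is $K(h)$-acyclic, and whose geometric
 fixed points $\Phi^UY$ are rationally nontrivial. Put
 $Z=F(EU_+,S_h)$. Then $Z\ot Y=F(EU_+,S_h\ot Y)=0$, so
 $\Phi^UZ\ot\Phi^UY=0$, so $\Q\ot\Phi^UZ=0$. The ring
 $\Q\ot\pi_0\Phi^UZ$ is the factor of $\Q\ot\pi_0S_h^{BU}$ cut out by
 $\iota_U$, so the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-upper}]
 A subgroup of index $p^j$ in $U=C_p^{h+1}$ has M\"obius number
 $(-1)^jp^{\binom{j}{2}}$. The lemma and the Gaussian binomial theorem
 give
 \[ 0=\epsilon(U)
    =\sum_j(-1)^jp^{\binom{j}{2}}\binom{h+1}{j}_{\!p}(pc)^{h+1-j}
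    =\prod_{i=0}^h(pc-p^i). \]
 As a consequence of the nilpotence theorem, an element of $\pi_0S_h$
 is invertible if its image in $\pi_0E_h$
 is~\cite[Section 5.1]{csy:amb}. The image of $c$ is $p^{h-1}$, so
 $pc-1$ and $c-1$ are invertible. We can thus cancel the factors with
 $i=0$ and $i=1$, which proves the first claim.

 Now put $y=p^m|BC_{p^m}|_h$. Each power $y^j$ is the sum of the
 elements $\epsilon(H)$ for $H\le C_{p^m}^j$. Up to isomorphism there
 are only finitely many Abelian groups of exponent dividing $p^m$ with
 at most $h$ generators. The powers of $y$ therefore span a
 finite-dimensional space over $\Q$.
\end{proof}

\section{Automorphisms of formal groups}\label{sec-fg}

From here until the last proof of the paper, we assume that $h\ge 3$
and write $n=h-1$. Let $\GG_0$ be a formal group of height $n$ over
$k=\overline{\mathbb{F}}_p$, and let $E$ be the associated Morava
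$E$-theory. Thus
\[ E_0=W(k)[\![u_1,\dots,u_{n-1}]\!],\qquad E_*=E_0[u^{\pm1}],\qquad
   |u|=2. \]
We write $\mx$ for the maximal ideal of $E_0$, and $\GG$ for the
universal deformation. The group $\Aut(\GG_0)$ of automorphisms over
$k$ acts on $E$ by $E_\infty$ maps~\cite{gh:mod}.

\begin{definition}
 An element $\gm\in\Aut(\GG_0)$ is \emph{elliptic} if the subfield
 $\Q_p[\gm^m]$ of $\Q\ot\End(\GG_0)$ has degree $n$ for all $m>0$.
 Given such an element, we let $I_m\le E_0$ be the ideal generated by
 all elements $a-\gm^m(a)$.
\end{definition}

As $n\ge 2$, an elliptic element has infinite order.

\begin{lemma}\label{lem-isolated}
 If $\gm$ is elliptic then $(p)+I_m$ contains a power of $\mx$.
\end{lemma}
\begin{proof}
 Let $\mathfrak q$ be a prime ideal containing $(p)+I_m$. Then $\gm^m$
 lifts to an automorphism of $\GG$ over $E_0/\mathfrak q$, and the
 lift generates a commutative $\Z_p$-algebra of rank at least $n$.
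 This algebra embeds in the endomorphism ring of $\GG$ over an
 algebraic closure of the fraction field. If the height there is $t$,
 then that ring is an order in a central division algebra of dimension
 $t^2$, so $t\ge n$. It follows that $u_1,\dots,u_{n-1}$ lie in
 $\mathfrak q$, and so $\mathfrak q=\mx$.
\end{proof}

We next recall generalised character theory, which is due to Hopkins,
Kuhn and Ravenel~\cite{hkr:char} for classifying spaces, and to
Lurie~\cite[Sections 4.7 and 4.8]{lu:ell} in general. For a $p$-space
$A$, the module $E^*A$ is finitely generated, $p^{-1}E^1A$ is zero,
and $p^{-1}E^0A$ is projective over $p^{-1}E_0$. Let $C$ be a finite
extension of $W(k)[1/p]$ with ring of integers $\OO$, let
$x\colon E_0\to\OO$ be a local map of $W(k)$-algebras, and let
$\Lambda$ be the $\Z_p$-dual of the Tate module of $x^*\GG$. Then
$\overline{C}\ot_{E_0}E^0A$ is naturally the ring of functions on the
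finite set
\[ L(A)=\colim_m\,[B(\Lambda/p^m),A]. \]
A basis of $\Lambda$ identifies this set with $[T^n,A]$. The group
$\Aut(\Lambda)$ acts on it through a finite quotient, with open
kernel.

If $x\gm=x$ then $\gm$ induces an automorphism of $x^*\GG$, and it
acts linearly on $\overline{C}\ot_{E_0}E^0A$. This action comes from
the resulting permutation of $L(A)$. Indeed, when $A=BG$ with $G$
Abelian this is clear from the identification
$\operatorname{spf}(E^0BG)=\Hom(G^*,\GG)$, and the general case
follows by naturality.

\begin{proposition}\label{prop-lift}
 Let $g\in GL_n(\Z)$ be unipotent, let $b>0$, and let $A_1,\dots,A_N$
 be $p$-spaces. Then there is an elliptic element $\gm$ and a map
 $x\colon E_0\to\OO$ as above such that
 \begin{itemize}
 \item[(a)] $x\gm=x$;
 \item[(b)] $x(\gm(u)/u)\equiv 1\pmod{p^b}$;
 \item[(c)] the trace of $\gm$ on $C\ot_{E_0}E^0A_i$ is
  $|\Map(M_g,A_i)|$ for all $i$.
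 \end{itemize}
\end{proposition}
\begin{proof}
 Write the transpose of $g$ as $1+\nu$. By making $\nu$ triangular and
 perturbing the entries just above the diagonal, we can approximate it
 by a $\Q_p$-conjugate of a single nilpotent Jordan block. We then
 replace that block by the companion matrix of $t^n-p^{na+1}$, where
 $a\ge b$ is large. This gives a matrix $\nu'\in M_n(\Z_p)$, as close
 to $\nu$ as we wish, such that $F=\Q_p[\nu']$ is a field of degree
 $n$ in which $\nu'$ has valuation $a+1/n$. Put $\lambda=1+\nu'$. Then
 $\lambda^m-1$ has valuation $a+1/n+v_p(m)$, so $\Q_p[\lambda^m]=F$
 for all $m>0$.

 Let $\GG'$ be a Lubin--Tate formal $\OO_F$-module over $\OO_F$. It
 has height $n$, and its rational Tate module has dimension one over
 $F$. We can thus identify that module $F$-linearly with $\Q_p^n$, in
 such a way that $T_p\GG'\subseteq\Z_p^n$. The group $\Z_p^n/T_p\GG'$
 is then a finite $\lambda$-invariant group of points of $\GG'$,
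 defined over some ring $\OO$ as above. Let $\GG''$ be the quotient of
 $\GG'$ by this group~\cite{lu:fin}. Its Tate module is $\Z_p^n$, and
 $\lambda$ descends to an automorphism of $\GG''$. The quotient map is
 a rational isomorphism on Lie algebras, so the derivative of this
 automorphism is $\lambda\in 1+p^b\OO$.

 Now choose an isomorphism between $\GG_0$ and the special fibre of
 $\GG''$. Let $x$ classify the resulting deformation, and let $\gm$ be
 the reduction of $\lambda$. Reduction is injective on endomorphisms,
 so $\gm$ is elliptic. The automorphism $\gm$ lifts to $\GG''$, which
 gives~(a), and the derivative gives~(b).

 The trace in~(c) is the number of fixed points of the transpose of
 $\lambda$ on $[T^n,A_i]$. If $\nu'$ is close enough to $\nu$, this is
 also the number of fixed points of $g$. On the other hand,
 $\Map(M_g,A_i)$ is the homotopy fixed point space of $g$ on
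 $\Map(T^n,A_i)$. Each $g$-invariant component $Z$ contributes a
 fibration over $Z$ with fibre $\Omega Z$, which has homotopy
 cardinality one, and the other components contribute nothing.
\end{proof}

\section{Twisted Hochschild homology}\label{sec-thh}

We need the following structure on topological Hochschild homology
with coefficients, for which see~\cite{lm:tay} and~\cite{kmn:poly}.
Let $R$ be a connective ring spectrum and $N$ a bimodule. We write
$N^{\ot m}$ for the tensor power over $R$. The spectrum
$\THH(R;N^{\ot m})$ has an action of $C_m$, and the Tate diagonal gives
a natural map
\[ \varphi_N\colon\THH(R;N)\to\THH(R;N^{\ot p})^{tC_p}. \]
The map $\varphi_{N^{\ot m}}$ is $C_m$-equivariant, and $\varphi_R$ is
the usual cyclotomic Frobenius. We let $\TR(R;N)$ be the fibre of
\[ \varphi-\can\colon
   \prod_{j\ge0}\THH(R;N^{\ot p^j})^{hC_{p^j}}\to
   \prod_{j\ge0}\bigl(\THH(R;N^{\ot p^{j+1}})^{tC_p}\bigr)^{hC_{p^j}}.
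\]
Projection to the first factor gives a map $\TR(R;N)\to\THH(R;N)$.

We write $Q_R(N)$ for the fibre of $\varphi_N$. This is an exact
functor of $N$, by the argument
of~\cite[Proposition III.1.1]{ns:tc}. It is also cyclically invariant:
for an $(R,R')$-bimodule $P$ and an $(R',R)$-bimodule $P'$ there is a
natural equivalence
\begin{equation}\label{eq-cyclic}
 Q_R(P\ot_{R'}P')\simeq Q_{R'}(P'\ot_RP).
\end{equation}

\begin{definition}
 Put $e=\tau_{\ge0}E$, so that $\pi_*e=E_0[u]$. For an elliptic
 element $\gm$, let $e_\gm$ be the bimodule $e$ with its right action
 twisted by $\gm$, and put
 \[ X_m=\THH(e;e_\gm^{\ot m})\simeq\THH(e;e_{\gm^m}). \]
\end{definition}

This construction is a symmetric monoidal functor of the pair
$(e,\gm)$, so $X_m$ is an $E_\infty$ ring with an action of $C_m$. The
underlying $E_\infty$ ring is the coequaliser of $1$ and $\gm^m$ on
$e$. In particular it is an $e$-algebra, with $\pi_0X_m=E_0/I_m$.

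\begin{lemma}\label{lem-X-acyclic}
 Every $X_m$-module is $T(i)$-acyclic for all $i>0$.
\end{lemma}
\begin{proof}
 We have a ring map $f\colon E\to X_m[u^{-1}]$ with $f\gm^m\simeq f$.
 Let $y\in E^0\mathbb{C}P^\infty$ be a coordinate. Then $f$ kills all
 the coefficients of the series $\gm^m(y)-y\in E_0[\![y]\!]$. As
 $\gm^m\ne1$, one of these is a unit, so $X_m[u^{-1}]=0$. Thus $u$ is
 nilpotent in $\pi_*X_m$, and $X_m$ lies in the thick subcategory
 generated by the $E_0$-module $X_m/u$. The claim follows, because
 Eilenberg--MacLane spectra are $T(i)$-acyclic.
\end{proof}

Although $u$ is nilpotent in $X_1$, any given power of it is far from
zero when $\gm$ is as in Proposition~\ref{prop-lift} and $b$ is large.

\begin{proposition}\label{prop-order}
 For each $s>0$ there is an integer $c_s\ne0$ with the following
 property. Suppose that $\gm$, $x$ and $b$ satisfy conditions~(a)
 and~(b) of Proposition~\ref{prop-lift}. If $t\in E_0$ and $tu^s$ is
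 divisible by $p^b$ in $\pi_{2s}X_1$, then $c_sx(t)\in p^b\OO$.
\end{proposition}
\begin{proof}
 Put $\ell=1+p$, and let $\psi$ be the central element of
 $\Aut(\GG_0)$ that acts on $\pi_{2i}e$ as multiplication by $\ell^i$.
 The multiplicative filtration $F^ie=\tau_{\ge2i}e$ induces a
 $\psi$-equivariant filtration of $X_1$ in which $F^iX_1$ is
 $2i$-connective. The $i$-th quotient $\mathrm{gr}^iX_1$ is the
 realisation of a simplicial spectrum whose terms are sums of spectra
 \[ \Sigma^{2i}(\pi_{2i_0}e)\ot\dots\ot(\pi_{2i_j}e),\qquad
    i_0+\dots+i_j=i. \]
 On each of these, $\psi$ is homotopic to multiplication by $\ell^i$.
 The skeletal filtration shows that $(\psi-\ell^i)^{2s+2}$ annihilates
 $\pi_q\mathrm{gr}^iX_1$ for $q\le 2s+1$. Therefore, if we put
 $f(z)=\prod_{i<s}(z-\ell^i)^{2s+2}$, then $f(\psi)$ annihilates
 $\pi_q(X_1/F^sX_1)$ in the same range.

 Given $y\in\pi_{2s}X_1$, we can thus lift $f(\psi)y$ to
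 $\pi_{2s}F^sX_1=\pi_{2s}\mathrm{gr}^sX_1$, and a second application
 of $f(\psi)$ removes the indeterminacy. This defines a homomorphism
 $\pi_{2s}X_1\to\pi_{2s}\mathrm{gr}^sX_1$. It sends $tu^s$ to
 $c_stu^s$, where $c_s=f(\ell^s)^2\ne0$.

 The target is the part in degree $2s$ of the quotient of $\pi_*e$ by
 the ideal generated by all elements $a-\gm(a)$. By hypothesis, $x$
 extends to a $\gm$-invariant ring map $\pi_*e\to\OO/p^b$ with
 $u\mapsto1$. We obtain a homomorphism $\pi_{2s}X_1\to\OO/p^b$ that
 sends $tu^s$ to $c_sx(t)$, and the claim follows.
\end{proof}

\section{The Segal conjecture}\label{sec-segal}

Choose a finite spectrum $V_0$ of type $n+1$. In this section and the
next, we say that a family of spectra is \emph{uniformly truncated} if
it is $d$-truncated for some $d$ that depends neither on the elliptic
element $\gm$ nor on $m$.

\begin{proposition}\label{prop-segal}
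 The fibre of $\varphi\colon V_0\ot X_m\to V_0\ot X_{pm}^{tC_p}$ is
 uniformly truncated.
\end{proposition}

We will reduce this to a statement that does not involve $\gm$, using
the next lemma. Note that if $\Phi$ is an exact functor from perfect
$e$-modules to spectra, then $E_0$ acts on the groups $\pi_*\Phi(P)$
by functoriality.

\begin{lemma}\label{lem-dev}
 There is an integer $d_0$ with the following property. If $\Phi$ is
 an exact functor as above, $\Phi(k)$ is $d$-truncated, and
 $\pi_*\Phi(e)$ is annihilated by one of the ideals $I_m$, then
 $V_0\ot\Phi(e)$ is $(d+d_0)$-truncated.
\end{lemma}
\begin{proof}
 Put $P_i=e/(p,u,u_1,\dots,u_i)$, so that $P_{n-1}=k$. By
 Lemma~\ref{lem-isolated}, some power of $\mx$ annihilates
 $\pi_*\Phi(P_i)$. If $\Phi(P_i)$ is $d$-truncated, then $u_i$ acts
 both injectively and nilpotently on $\pi_q\Phi(P_{i-1})$ for $q>d$,
 so $\Phi(P_{i-1})$ is $d$-truncated. Thus $\Phi(P_0)$ is
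 $d$-truncated.

 We have $V_0\ot E=0$, so $p$ and $u$ act nilpotently on the perfect
 module $V_0\ot e$. This module can therefore be built from
 $P_0=e/(p,u)$ by finitely many shifts, cofibres and retracts, in a
 way that does not depend on $\Phi$. As
 $\Phi(V_0\ot e)=V_0\ot\Phi(e)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-segal}]
 We regard $e$-modules as symmetric bimodules, and apply the lemma to
 $\Phi(P)=Q_e(P\ot_ee_{\gm^m})$. The fibre in question is
 $V_0\ot\Phi(e)$.

 An element $a\in E_0$ gives an endomorphism of the bimodule $e$. By
 naturality of~\eqref{eq-cyclic} in both variables, left and right
 multiplication by $a$ on $e_{\gm^m}$ induce the same map on
 $\pi_*\Phi(e)$. This shows that $I_m$ annihilates $\pi_*\Phi(e)$.

 The bimodule $k\ot_ee_{\gm^m}$ is discrete, and $\gm$ acts trivially
 on $k$, so this bimodule is just $k$. Using~\eqref{eq-cyclic} again,
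 we get
 \[ \Phi(k)=Q_e(k)\simeq Q_k(k\ot_ek). \]
 This is independent of $\gm$ and $m$, so we need only check that it
 is bounded above. The homotopy of $k\ot_ek$ has finite total
 dimension over $\pi_0(k\ot_ek)=k$, so the Postnikov tower builds this
 bimodule from finitely many shifts of $k$. Finally, $Q_k(k)$ is
 bounded above, because $\pi_*\THH(k)=k[\sigma]$ with $|\sigma|=2$ and
 the Frobenius map inverts $\sigma$~\cite[Section IV.4]{ns:tc}.
\end{proof}

\section{Boundedness of $\TR$}\label{sec-tr}

The object of this section is to prove the following result.

\begin{theorem}\label{thm-tr}
 There is a nontrivial finite spectrum $W$ such that
 $W\ot\TR(e;e_\gm)$ is uniformly truncated.
\end{theorem}

We will construct a periodic self-map, like the B\"okstedt elements
of~\cite{bhls:tel}, which is a transfer for the circle action. In
homology such transfers are visible in the calculations
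of~\cite{ar:hopf} and~\cite{br:diff}. We pass to homotopy by smashing
with a suitable finite complex.

Let $\St$ be the Steenrod algebra, and let $\St(l)$ be the usual
finite subalgebra, which contains the Milnor primitives
$Q_0,\dots,Q_l$. For any spectrum $Y$, the inclusion
$\Fp\to\THH(\Fp)$ and the circle action give an operator
\[ \partial\colon H_qY\to\pi_{q+1}(Y\ot\THH(\Fp)),\qquad
   \pi_*(Y\ot\THH(\Fp))=H_*Y[\sigma]. \]
This is a derivation for external products, so its components are
primitive elements of odd degree in $\St$. Thus
\begin{equation}\label{eq-connes}
 \partial y=\sum_{i\ge0}\kappa_iQ_i(y)\sigma^{p^i}
\end{equation}
for some $\kappa_i\in\Fp$. These constants are nonzero. To see this,
take $Y=\Fp$. B\"okstedt's calculation says that $H_*\THH(\Fp)$ is
polynomial over the dual Steenrod algebra on $\partial\bar\tau_0$, and
that $\partial\bar\tau_i=(\partial\bar\tau_0)^{p^i}$;
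see~\cite[Section 5]{ar:hopf}. (For $p=2$, read $\bar\xi_{i+1}$ in
place of $\bar\tau_i$.)

\begin{lemma}\label{lem-class}
 For each $D\ge0$ there is a nontrivial finite spectrum $V_1$ and a
 homogeneous element $z_1\in\pi_*(\End(V_1)\ot\tau_{\le D}S)$, with
 image $\xi\in H_*\End(V_1)$, such that $\partial\xi$ is invertible in
 $H_*\End(V_1)[\sigma^{\pm1}]$.
\end{lemma}
\begin{proof}
 Put $\tau=\tau_{\le D}S$. As $\St$ is coherent, $H^*\tau$ is finitely
 presented, so $H^*\tau=\St\ot_{\St(l)}N$ for some $l$ and some finite
 $\St(l)$-module $N$. Let $\iota\in N$ be the bottom class, and let
 $\alpha\colon N\to\Fp$ be induced by the unit $S\to\tau$, so that
 $\alpha(\iota)=1$.

 By a theorem of Mitchell~\cite{mi:fin}, there is a nontrivial finite
 spectrum $V_1$ whose cohomology is free over $\St(l+1)$. Put
 $Y=\End(V_1)$. The operation $Q_{l+1}$ commutes with $\St(l)$ in the
 graded sense, and $H_*Y$ is free over the Hopf subalgebra
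 $\St(l)\ot E[Q_{l+1}]$. Its $\St(l)$-invariants are therefore free
 over the exterior algebra $E[Q_{l+1}]$. They contain the identity
 element, which is killed by $Q_{l+1}$, so there is an
 $\St(l)$-invariant element $\xi$ with $Q_{l+1}\xi=1$.

 For $i\le l$ we have $Q_i\xi=0$, and for $i>l+1$ the element $Q_i\xi$
 is an endomorphism of $H_*V_1$ of negative degree. It follows
 from~\eqref{eq-connes} that $\partial\xi$ is the sum of
 $\kappa_{l+1}\sigma^{p^{l+1}}$ and a nilpotent element, so it is
 invertible once $\sigma$ is inverted.

 It remains to lift $\xi$. The module
 $H^*(Y\ot\tau)=\St\ot_{\St(l)}(H^*Y\ot N)$ is free, so $Y\ot\tau$ is
 a wedge of shifts of $\Fp$, and
 \[ \pi_*(Y\ot\tau)=\Hom_{\St(l)}(H^*Y\ot N,\Fp). \]
 The map from this group to $H_*Y$ is restriction to $H^*Y\ot\iota$,
 so we can take $z_1=\xi\ot\alpha$.
\end{proof}

\begin{proposition}\label{prop-beta}
 There is a nontrivial finite spectrum $W$ of the form $V_0\ot V$, and
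 an integer $q_0$, such that for all elliptic $\gm$ and all $m$ there
 is a $C_m$-equivariant map
 \[ \beta\colon\Sigma^{q_0+1}W\ot X_m\to W\ot X_m \]
 with the following properties.
 \begin{itemize}
 \item[(a)] It factors equivariantly through
  $\Sigma^{q_0}S^1_+\ot W\ot X_m$.
 \item[(b)] Its cofibre is uniformly truncated.
 \end{itemize}
\end{proposition}
\begin{proof}
 Let $J$ be the connective cover of the homotopy fixed points of $\gm$
 on $e$. We have maps $(J,1)\to(e,\gm)\to(k,1)$ of $E_\infty$ rings
 with an automorphism. They give equivariant ring maps
 \[ \THH(J)\to X_m\to\THH(k). \]
 The space of ring maps $J\to k$ is discrete, so the composite is the
 map induced by $J\to k$ in the usual way.

 The spectrum $\End(V_0)\ot e$ is bounded above. We can thus choose
 $D$, independent of $\gm$, such that $\End(V_0)\ot J$ and
 $\End(V_0)\ot k$ are $D$-truncated. The unit of each of these rings
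 factors uniquely through $\tau_{\le D}S$. Take $V_1$ and $z_1$ from
 Lemma~\ref{lem-class}, let $q_0$ be the degree of $z_1$, and put
 $V=V_0\ot V_1$. Then $z_1$ gives an element
 $z\in\pi_{q_0}(\End(V)\ot J)$. By the uniqueness just mentioned, its
 image in $\pi_*(\End(V)\ot k)$ is $1\ot\xi$.

 The transfer of $z$ is the circle-equivariant map
 \[ S^{q_0+1}\to\Sigma^{q_0+1}D(S^1_+)\simeq\Sigma^{q_0}S^1_+
    \to\End(V)\ot\THH(J). \]
 Multiplication by this class is a $C_m$-equivariant self-map of
 $V\ot X_m$, which factors as in~(a). We define $\beta$ by smashing
 this self-map with $V_0$.

 Let $Z$ be the cofibre of the self-map of $V\ot X_m$. It is an
 $X_m$-module, so $I_m$ annihilates $\pi_*Z$. By Lemma~\ref{lem-dev},
 applied to $\Phi(P)=Z\ot_eP$, it is enough to show that $Z\ot_ek$ is
 uniformly truncated.

 First consider $Z'=Z\ot_{X_m}\THH(k)$. This is the cofibre of
 $1\ot\partial\xi$ on $V\ot\THH(k)$, so it is independent of $\gm$ and
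 $m$. Its homotopy is a finitely generated $k[\sigma]$-module that
 vanishes when we invert $\sigma$, so $Z'$ is bounded above. Next, put
 $B=k\ot_ek$. We have
 \[ X_m\ot_ek=k\ot_{e\ot e}e=k\ot_{k\ot k}B, \]
 so $Z\ot_ek$ is a $B$-module with $(Z\ot_ek)\ot_Bk=Z'$. The Postnikov
 tower builds the $B$-module $B$ from finitely many shifts of $k$. It
 therefore builds $Z\ot_ek$ from the same shifts of $Z'$, which
 proves~(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tr}]
 Put $Y_j=W\ot X_{p^j}$, so that $W\ot\TR(e;e_\gm)$ is the fibre of
 \[ \varphi-\can\colon\prod_jY_j^{hC_{p^j}}\to
    \prod_j(Y_{j+1}^{tC_p})^{hC_{p^j}}. \]
 Products and homotopy fixed points preserve $d$-truncated spectra.
 Thus Proposition~\ref{prop-segal} shows that $\varphi$ is an
 isomorphism on $\pi_q$ for all $q$ above a uniform bound. Similarly,
 Proposition~\ref{prop-beta}(b) shows that above a uniform bound every
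 element of $\pi_qY_{j+1}^{hC_{p^{j+1}}}$ is in the image of $\beta$.
 As $S^1$ is a finite free $C_p$-complex, we have
 $(S^1_+\ot Y_{j+1})^{tC_p}=0$, and so $\can\circ\beta=0$ by
 Proposition~\ref{prop-beta}(a). In high degrees, therefore, $\can$ is
 zero and $\varphi-\can$ is an isomorphism.
\end{proof}

We will use the theorem in the following form. The deduction is due to
Mahowald and Rezk~\cite{mr:bc}; we repeat it in order to keep track of
the bound.

\begin{corollary}\label{cor-inj}
 There are integers $r\ge h$ and $d_1$ such that the map
 \[ \pi_q\bigl(\TR(e;e_\gm)/p^b\bigr)\to
    \pi_qL_r^f\bigl(\TR(e;e_\gm)/p^b\bigr) \]
 is injective for all $q>d_1$, all $b>0$ and all elliptic $\gm$.
\end{corollary}
\begin{proof}
 Write $Z=\TR(e;e_\gm)/p^b$, so that $W\ot Z$ is $d$-truncated for
 some $d$ independent of $\gm$ and $b$. Choose $r\ge h$ such that $W$
 has type at most $r+1$, and let $w$ be the top degree of $H_*W$.

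 An element of the kernel factors through a finite spectrum of type
 greater than $r$. By coning off large powers of periodic self-maps in
 turn~\cite{hs:nil}, we see that it factors through $\Sigma^qF$ for
 some connective finite spectrum $F$ of type $r+1$. Put $Z'=DF\ot Z$.
 The homotopy of $Z'$ is $p$-power torsion, and it is bounded above by
 the thick subcategory theorem. The cells of $DF$ have dimension at
 most zero, so $W\ot Z'$ is $d$-truncated. If $\pi_aZ'$ is the highest
 nonzero group, then
 \[ \pi_{a+w}(W\ot Z')=H_w(W;\pi_aZ')\ne0, \]
 so $a\le d-w$. Thus $[\Sigma^qF,Z]=0$ for $q>d-w$, and we can take
 $d_1=d-w$.
\end{proof}

\section{Square-zero extensions}\label{sec-sqz}

For a connected $e$-bimodule $N$, we write $\Kt(N)$ for the fibre of
the split surjection $K(e\oplus\Sigma^{-1}N)\to K(e)$. Perfect modules
over the trivial square-zero extension $e\oplus\Sigma^{-1}N$ can be
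described as pairs $(P,f)$, where $P$ is a perfect $e$-module and
$f\colon P\to N\ot_eP$. The projective modules are the pairs in which
$P$ is projective. There is a natural trace map
$\Kt(N)\to\THH(e;N)$, whose restriction to $\Map(P,N\ot_eP)$ is the
Hattori--Stallings trace; see~\cite{dm:stab} and~\cite{hns:tr}.

The next result is due to Lindenstrauss and McCarthy~\cite{lm:tay}.
It was extended from discrete rings to connective ring spectra by
Pancia~\cite{pa:good}.

\begin{theorem}\label{thm-lm}
 For connected $N$, the Taylor tower of $\Kt(N)$ converges, and its
 $m$-th layer is $\THH(e;N^{\ot m})_{hC_m}$. The trace lifts naturally
 to a map $\Kt(N)\to\TR(e;N)$. \qed
\end{theorem}

We also need the following theorem of
Kuhn~\cite[Sections 2.3 and 2.5]{ku:loc}.

\begin{theorem}\label{thm-kuhn}
 For each $i>0$ there is a map
 \[ L_{T(i)}\bigvee_{m>0}(Y^{\ot m})_{h\Sigma_m}\to
    L_{T(i)}\Sigma^\infty\Omega^\infty Y, \]
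 natural in the spectrum $Y$. It is an equivalence if $Y$ is
 $T(j)$-acyclic for $0<j<i$ and the connectivity of $Y$ exceeds a
 bound depending only on $i$ and $p$. \qed
\end{theorem}

Finally, recall the purity theorem~\cite{lmmt:pur,cmnn:desc}. It says
that for $i\ge2$, a map of ring spectra which is an equivalence for
$T(i-1)$ and $T(i)$ induces a $T(i)$-equivalence on $K$-theory.

\begin{proposition}\label{prop-pure}
 There is an integer $s_0$ such that for all $s\ge s_0$ and all
 elliptic $\gm$, the spectrum $\Kt(\Sigma^{2s}e_\gm)$ is
 $T(i)$-acyclic for every $i>0$ other than $i=h$.
\end{proposition}
\begin{proof}
 Put $N=\Sigma^{2s}e_\gm$. Both $e$ and $N$ are $T(j)$-acyclic for
 $j>n$, so the case $i>h$ follows from purity. Suppose instead that
 $0<i\le n$.

 Let $\Gamma$ be the local cohomology functor on $e$-modules for the
 ideal $\mx=(p,u_1,\dots,u_{n-1})$, and put $N'=\Gamma e\ot_eN$. This
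 is $(2s-n)$-connective, and it is $T(j)$-acyclic for $j<n$. As $\gm$
 preserves $\mx$, we have $(N')^{\ot m}\simeq\Gamma e\ot_eN^{\ot m}$.
 The map $\THH(e;(N')^{\ot m})\to\THH(e;N^{\ot m})$ is thus a
 suspension of $\Gamma X_m\to X_m$, which is an equivalence modulo $p$
 by Lemma~\ref{lem-isolated}. By Theorem~\ref{thm-lm}, the map
 $\Kt(N')\to\Kt(N)$ is an equivalence modulo $p$. It will therefore
 suffice to prove that $\Kt(N')$ is $T(i)$-acyclic.

 For a connected bimodule $Y$, let $\mathcal P(Y)$ be the space of
 pairs $(P,f\colon P\to Y\ot_eP)$ with $P$ finitely generated and
 projective. The connective $K$-theory of $e\oplus\Sigma^{-1}Y$ is the
 group completion of $\mathcal P(Y)$, namely
 $\colim_j\Sigma^{-j}\Sigma^\infty B^j\mathcal P(Y)$. The iterated bar
 construction is a realisation of powers of $\mathcal P(Y)$. Each such
 power fibres over the corresponding power of $\mathcal P(0)$, with
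 fibres $\Omega^\infty\HH(Y)$, where
 \[ \HH(Y)=\bigoplus_a F_e(P_a,Y\ot_eP_a) \]
 is a finite sum of retracts of $Y$. The structure maps are given by
 block sums and projections, so on fibres they come from maps of
 spectra. After splitting off the zero section, we have expressed
 $\Kt(Y)$ as an iterated colimit of desuspensions of the spectra
 $\Sigma^\infty\Omega^\infty\HH(Y)$.

 The functors $\HH$ are exact, so the $m$-th Taylor layer of
 $\Sigma^\infty\Omega^\infty\HH(Y)$ is
 $(\HH(Y)^{\ot m})_{h\Sigma_m}$. For functors with values in spectra,
 Taylor layers commute with colimits. If $s$ is large then
 Theorem~\ref{thm-kuhn} applies to all the spectra $\HH(N')$. Passing
 to the colimit, we find that $\Kt(N')$ is $T(i)$-locally the wedge of
 its Taylor layers. These are homotopy orbit spectra of $X_m$-modules,
 so they are $T(i)$-acyclic by Lemma~\ref{lem-X-acyclic}.
\end{proof}

\section{Cardinalities and Lefschetz numbers}\label{sec-lef}

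We now fix $s\ge s_0$ with $2s>d_1$. Given an elliptic element $\gm$,
we put $N=\Sigma^{2s}e_\gm$ and $M=\Kt(N)$.

Let $\DD$ be the symmetric monoidal category of perfect $e$-modules
$P$ equipped with an equivalence $\theta\colon P\to e_\gm\ot_eP$. It
acts by tensor product on the category $\EE$ of pairs
$(P',f\colon P'\to N\ot_eP')$, compatibly with the functor that
forgets $f$. This makes $M$ a module over $K(\DD)$.

\begin{definition}
 For a $p$-space $A$, we put $P_A=\tau_{\ge0}E^A$. The homotopy of
 this module is finitely generated over the regular ring $E_0[u]$, so
 it is perfect. The action of $\gm$ makes it an object of $\DD$. We
 write $t_A\in\pi_0X_1=E_0/I_1$ for the Hattori--Stallings trace of
 its structure map $\theta$.
\end{definition}

\begin{lemma}\label{lem-action}
 The class $[P_A]$ acts on $L_{T(h)}M$ as multiplication by $|A|_h$.
\end{lemma}
\begin{proof}
 Define $\DD'$ in the same way as $\DD$, using $E$ in place of $e$. In
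 the category of pairs $(P',f)$ over $E$, let $\EE'$ be the thick
 subcategory generated by $(E,0)$. It contains all pairs $(P',0)$, so
 it is closed under the action of $\DD'$. The functor $\EE\to\EE'$ is
 $\DD$-linear. It is extension of scalars along
 \[ e\oplus\Sigma^{2s-1}e_\gm\to E\oplus\Sigma^{2s-1}E_\gm. \]
 The cofibre of this ring map is bounded above, so purity gives
 $L_{T(h)}K(\EE)\simeq L_{T(h)}K(\EE')$. The image of $P_A$ in $\DD'$
 is $E^A$. It therefore suffices to show that $[E^A]=|A|_h$ in
 $\pi_0L_{T(h)}K(\DD')$.

 Let $\mathcal C$ be the category of dualisable $T(n)$-local spectra.
 By~\cite[Proposition 2.2]{bcsy:card}, the class of
 $L_{T(n)}\Sigma^\infty A_+\simeq S_n^A$ in
 $\pi_0L_{T(h)}K(\mathcal C)$ is $|A|_h$. Dualisable $K(n)$-local
 $E$-modules are perfect, so $Y\mapsto L_{T(n)}(E\ot Y)$ is an exact
 symmetric monoidal functor $\mathcal C\to\DD'$. It carries $S_n^A$ to
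 $E^A$, so the claim follows.
\end{proof}

\begin{lemma}\label{lem-trace}
 There is an element $w\in\pi_{2s}M$ such that for all $A$, the trace
 of $[P_A]w$ in $\pi_{2s}\THH(e;N)=\pi_0X_1$ is $t_A$. Moreover, if
 $x\colon E_0\to\OO\subset C$ satisfies $x\gm=x$, then $x(t_A)$ is the
 trace of $\gm$ on $C\ot_{E_0}E^0A$.
\end{lemma}
\begin{proof}
 For $(P,\theta)\in\DD$, we can regard $\theta$ as an element of
 $\pi_{2s}\Map(P,N\ot_eP)$. Its image in $K$-theory is an element
 $w_P\in\pi_{2s}M$, whose trace is the Hattori--Stallings trace of
 $\theta$. By construction we have $w_P=[P]w_e$, so we can take
 $w=w_e$.

 By naturality of traces, $x(t_A)$ is the Lefschetz number of $\gm$ on
 $C\ot_eP_A=C\ot_{E_0}(P_A/u)$. The homotopy groups of $P_A/u$ are
 $E^0A$ in degree zero and $E^{-1}A$ in degree one. After inverting
 $p$, the first is projective and the second vanishes. This gives the
 second claim.
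\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
 We start with~(b). If $h=2$ then $g=1$, and the required homomorphism
 is given by Morava $E$-theory, so we may assume that $h\ge3$. The
 number $|\Map(M_g,A)|$ is multiplicative in $A$, and we saw in the
 proof of Proposition~\ref{prop-lift} that it is an integer. We thus
 need only show that if $\sum_ia_i|A_i|_h=0$ with $a_i\in\Z$, then the
 integer
 \[ \delta=\sum_ia_i\,|\Map(M_g,A_i)| \]
 is zero.

 Let $b$ be a positive integer, and choose $\gm$ and $x$ as in
 Proposition~\ref{prop-lift}. Put $\Theta=\sum_ia_i[P_{A_i}]$ and
 $t=\sum_ia_it_{A_i}$. Lemma~\ref{lem-trace} gives $x(t)=\delta$, and
 Lemma~\ref{lem-action} shows that $\Theta$ is null as a self-map of
 $L_{T(h)}M$.

 By Proposition~\ref{prop-pure}, the spectrum $M/p^b$ is
 $T(i)$-acyclic for all $i\ge0$ other than $h$. Let $F$ be the fibre
 of $L_h^fS\to L_{h-1}^fS$, which is Bousfield equivalent to $T(h)$.
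 With $r$ as in Corollary~\ref{cor-inj}, we have natural equivalences
 \[ L_r^f(M/p^b)\simeq F\ot M/p^b\simeq F\ot(L_{T(h)}M)/p^b. \]
 It follows that $\Theta w$ maps to zero in $\pi_{2s}L_r^f(M/p^b)$.

 Now multiplication by $u^s$ is a map of bimodules $N\to e_\gm$, which
 gives maps
 \[ M\to\TR(e;N)\to\TR(e;e_\gm)\to X_1. \]
 The composite sends $\Theta w$ to $tu^s$. As $2s>d_1$,
 Corollary~\ref{cor-inj} shows that $\Theta w$ maps to zero in
 $\pi_{2s}(\TR(e;e_\gm)/p^b)$. Thus $tu^s$ is divisible by $p^b$ in
 $\pi_{2s}X_1$, and Proposition~\ref{prop-order} shows that $p^b$
 divides $c_s\delta$. Neither $c_s$ nor $\delta$ depends on $b$, so
 $\delta=0$. This proves~(b).

 For~(a), Proposition~\ref{prop-upper} shows that the minimal
 polynomial divides the one stated. Given $1\le i\le h-1$, let $g$ be
 a unipotent matrix in Jordan form with exactly $i$ blocks. Then
 $H^1(M_g;\Fp)$ has dimension $i+1$, so $|\Map(M_g,BC_p)|=p^i$.
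 Part~(b) now shows that $p^i$ is a root of the minimal polynomial.

 Finally, suppose that $h\ge3$. The element $|BC_p|_h-p^{h-1}$ is not
 nilpotent, by~(a). Its image in $\pi_0L_{K(h)}S$ is nilpotent, so a
 suitable power proves the first half of~(c). For the second half, let
 $g_a$ be the elementary matrix with a single off-diagonal entry
 $p^a$. Then $H_1(M_{g_a};\Z)=\Z^{h-1}\oplus\Z/p^a$, so the
 corresponding homomorphism sends $|BC_{p^m}|_h$ to
 $p^{m(h-2)+\min(a,m)}$. The subalgebra of $\Q\ot\pi_0S_h$ generated
 by $|BC_{p^m}|_h$ therefore has at least $m+1$ homomorphisms to $\Q$.
 It is finite-dimensional by Proposition~\ref{prop-upper}, so it
 contains $m+1$ nonzero orthogonal idempotents. As $m$ is arbitrary,
 this completes the proof.
\end{proof}

\end{document}
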